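\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=80pt]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\dist}{dist}

\title[Homology and $K$-theory beyond the Baum--Connes conjecture]{Homology and $K$-theory beyond the Baum--Connes conjecture:\\ principal ample groupoids and finitely presented groups}
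\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homology groups of a minimal principal ample groupoid and the $K$-groups of its reduced C$^*$-algebra can be prescribed independently, as arbitrary countable rational vector spaces. This disproves the rational HK conjecture. We also construct a finitely presented group that embeds in no group satisfying the Baum--Connes conjecture without coefficients. The canonical trace on its $K_0$-group takes every computable real value.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper asks how much the homology of an ample groupoid $G$ knows about the $K$-theory of the reduced C$^*$-algebra $C^*_r G$.

For minimal homeomorphisms of the Cantor set and for shifts of finite type, the two invariants agree. Matui's HK conjecture \cite{Mat16} predicted that $K_i(C^*_r G) \simeq \bigoplus_n H_{2n+i}(G)$ for all minimal effective groupoids over the Cantor set. Scarparo \cite{Sca} disproved this using torsion in the stabilizers, and Deeley \cite{Dee} found a principal counterexample, in which the two sides differ by torsion. What remained is the \emph{rational HK conjecture} \cite[Conjecture 1.2]{Dee}: for minimal principal ample groupoids, the two sides are isomorphic after tensoring with $\Q$.

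On the positive side, Proietti and Yamashita \cite{PY} constructed a spectral sequence
\begin{equation}\label{eq:PY}
E^2_{pq} = H_p(G, K_q(\mathbb C)) \Rightarrow K_{p+q}(C^*_r G)
\end{equation}
for groupoids with torsion-free stabilizers that satisfy the strong Baum--Connes conjecture. The HK conjecture holds for principal groupoids of low dynamic asymptotic dimension \cite{BDGW}. Assuming the rational Baum--Connes conjecture and torsion-free stabilizers, the rational isomorphism was proved by Deeley and Willett for transformation groupoids \cite{DW}, and by Proietti and Yamashita in general \cite{PYch}.

Higson, Lafforgue and Skandalis \cite{HLS} showed that the Baum--Connes conjecture fails for some groupoids, and for some groups with coefficients. They detect the failure along a closed invariant subset, so their groupoids are not minimal. This leaves two questions. Does any abstract relation between homology and $K$-theory survive for minimal principal groupoids? And can the failure occur when $C^*_r G$ is the C$^*$-algebra of a group?

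\medskip
Our first result says that, rationally, no relation survives.

\begin{theoremA}[Theorem \ref{thm:independence}]\label{thm:a}
Let $A_0, A_1, A_2, \dots$ and $B_0, B_1$ be countable $\Q$-vector spaces. There is a second countable, Hausdorff, minimal, principal, ample groupoid $G$ over the Cantor set such that
\[
H_n(G) \simeq A_n \quad (n \ge 0), \qquad K_i(C^*_r G) \simeq B_i \quad (i = 0, 1).
\]
\end{theoremA}

In particular the rational HK conjecture is false, and either side of \eqref{eq:PY} can vanish while the other has infinite rank.

Our second result concerns the canonical trace $\tau$ of a group C$^*$-algebra. By a theorem of L\"uck \cite{Luc}, it takes rational values on the image of the assembly map.

\begin{theoremA}[Theorem \ref{thm:trace} and Corollary \ref{cor:fp}]\label{thm:b}
Every positive real number is the trace of a projection in a matrix algebra over $C^*_r \Gamma$, for some finitely generated group $\Gamma$. There is a finitely presented group $\Pi$ such that $\tau(K_0(C^*_r \Pi))$ contains every computable real number. For every countable group containing $\Pi$, the Baum--Connes assembly map without coefficients has a cokernel of infinite rank.
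\end{theoremA}

We have an unconfirmed recollection that finitely generated counterexamples to the coefficient-free conjecture, one of them detected by an irrational trace, were announced by OpenAI in 2026. We have not seen such a text, and no proof below depends on one. We therefore claim no priority for the existence of a finitely generated counterexample, or for the idea of detecting it by the trace. What Theorem \ref{thm:b} would add is the prescribed trace and the finite presentation.

As in \cite{HLS}, both proofs use the projection onto constant functions on a family of expanders. For Theorem \ref{thm:a} we stack the expanders into a tree. Shifting the projection down the tree shows that the root has class zero in $K$-theory. We compactify the tree in such a way that the root survives in rational homology and all higher rational homology vanishes. Three operations on groupoids then turn this single discrepancy into an arbitrary one. The use of a profinite completion to obtain a principal groupoid follows Alekseev and Finn-Sell \cite{AFS}, and the passage to a minimal groupoid models a construction of Kumjian \cite{Kum}.

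For Theorem \ref{thm:b} we have $C^*_r \Gamma = C^*_r(\Lambda \ltimes \Xi)$, where $\Lambda$ is a group containing expanders, in the manner of Gromov and Osajda \cite{Gro,Osa}, and $\Xi$ is a linear subshift. Austin \cite{Aus} used linear subshifts to produce kernels of irrational von Neumann dimension, see also \cite{Gra,PSZ}. To place such a kernel projection in the C$^*$-algebra one needs a spectral gap. We obtain it by imposing an error-correcting code on every copy of every expander.

\medskip
Section \ref{sec:prelim} fixes conventions and states the results we quote. Section \ref{sec:operations} develops the three operations. In Section \ref{sec:HK} we construct the groupoid of the tree and prove Theorem \ref{thm:a}. Section \ref{sec:groups}, which is independent of the previous two, proves Theorem \ref{thm:b}. The small cancellation arguments that it needs are given in Appendix \ref{sec:app}.

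\section{Preliminaries}\label{sec:prelim}

\subsection{Ample groupoids}

All groupoids are second countable, locally compact, Hausdorff, and ample. A groupoid is \emph{principal} if its stabilizers are trivial, and \emph{minimal} if its orbits are dense.

\begin{defi}
A \emph{grading} of $G$ is a continuous homomorphism $c \colon G \to \Z$ with principal kernel. A \emph{proper extension} of $G$ is a groupoid $G \ltimes Z$ whose anchor map $Z \to G^{(0)}$ is proper and surjective. A \emph{morphism} $G \to H$ is an identification of a proper extension of $G$ with an open subgroupoid of $H$.
\end{defi}

Countably many homeomorphisms between open subsets of a totally disconnected space \emph{generate} a groupoid, consisting of the germs of their composites and inverses. It is principal exactly when every composite is the identity near each of its fixed points. If it has a grading $c$, then it is automatically Hausdorff, because the range, the source and $c$ together separate its elements.

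\subsection{Homology and \texorpdfstring{$K$}{K}-theory}

We write $H_\bullet(G)$ for the homology of the bar complex $C_c(G^{(\bullet)}, \Z)$ \cite{CM,Mat12}, and abbreviate $K_\bullet(G) = K_\bullet(C^*_r G)$. A compact open set $B \subset G^{(0)}$ has a class $[B]$ in both $H_0(G)$ and $K_0(G)$. We use the following standard facts.

\begin{itemize}
\item[(P1)] A morphism acts on both invariants, by pullback followed by extension by zero. It sends $[B]$ to the class of the preimage of $B$. Both invariants are additive for disjoint unions, and continuous for increasing unions of open subgroupoids and for inverse limits of proper extensions.
\item[(P2)] Restriction to an open set meeting every orbit changes neither invariant \cite{Mat12,FKPS}.
\item[(P3)] An open invariant set and its complement give a natural long exact sequence in homology. They also give one in $K$-theory if the restriction to the complement is amenable.
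\item[(P4)] The K\"unneth formula holds for $H_\bullet(G \times H)$ \cite[Theorem 2.4]{Mat16}. It holds for $K_\bullet(G \times H)$ if $H$ is amenable \cite{Tu,Sch}.
\item[(P5)] If a group $F$ acts on $G$, there is a spectral sequence $H_p(F, H_q(G)) \Rightarrow H_{p+q}(F \ltimes G)$. If $c \colon G \to \Z$ is a continuous homomorphism, with skew product $G \times_c \Z$, there is one of the form $H_p(\Z, H_q(G \times_c \Z)) \Rightarrow H_{p+q}(G)$ \cite[Theorem 3.8]{Mat12}.
\item[(P6)] Let $G_\pi$ be the Deaconu--Renault groupoid of a surjective local homeomorphism $\pi$, and let $\pi_*$ be summation over the fibers of $\pi$. Then $H_0(G_\pi) = \coker(1 - \pi_*)$, $H_1(G_\pi) = \ker(1 - \pi_*)$, and the higher groups vanish \cite[Section 6]{FKPS}.
\item[(P7)] Let $\cE$ be a directed graph in which each vertex emits finitely many edges. Its groupoid $G_\cE$ has as unit space the set $\partial \cE$ of infinite paths and of finite paths ending at sinks. It is amenable, and graded by the lag. Send each non-sink $v$ to $v - \sum_{v \to w} w$ in the free abelian group on all vertices. The resulting homomorphism has cokernel $H_0(G_\cE) \simeq K_0(G_\cE)$ and kernel $H_1(G_\cE) \simeq K_1(G_\cE)$, and the higher homology vanishes. A vertex represents the set of paths starting there \cite{NO,RS}.
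\end{itemize}

\subsection{Expanders}\label{sec:expanders}

Let $F_n$ be the principal congruence subgroup of level $3^{n+1}$ in $\mathrm{SL}_2(\Z)$. Then $F = F_0$ is a free group of rank $3$, we have $[F_n : F_{n+1}] = 27$, and $\bigcap_n F_n$ is trivial. Let $\mu \in \Q F$ be the average of a finite symmetric generating set. By Selberg's theorem there is $\delta > 0$ such that $\mu \le 1 - \delta$ on the orthogonal complement of the constants in $\ell^2(F/F_n)$, for every $n$ \cite[Section 4.4]{Lub}.

In Section \ref{sec:groups} we need a second family. Put $d = 258$. For every large prime $r \equiv 1 \pmod{4 \cdot 257}$ there is a connected $d$-regular graph with $r(r^2-1)/2$ vertices and girth at least $2 \log_{257} r$, whose eigenvalues other than $d$ have absolute value at most $2\sqrt{d-1}$ \cite{LPS}. The ratios of consecutive such primes tend to $1$. So for all $k$ beyond some $k_1$ we can choose one of these graphs, $\Theta_k$, such that its vertex set $V_k$ satisfies
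\[
k \le |V_k| \le 2k, \qquad \operatorname{girth}(\Theta_k) \ge 16\, \ell_k, \qquad \text{where } \ell_k = \lfloor \tfrac{1}{24} \log_{257} k \rfloor \ge 1.
\]
We use the least suitable prime, so that $\Theta_k$ is computable from $k$. A ball of radius $3 \ell_k$ in $\Theta_k$ has at most $2 k^{1/8}$ vertices.

\subsection{The Baum--Connes conjecture and the trace}

The conjecture for a countable group $\Gamma$ asserts that the assembly map $K^\Gamma_\bullet(\underline{E}\Gamma) \to K_\bullet(C^*_r \Gamma)$ is bijective. We need only one fact about this map.

\begin{theo}[\cite{Luc}]\label{thm:luck}
On the image of the assembly map, the canonical trace takes values in the subring of $\Q$ generated by the inverses of the orders of the finite subgroups of $\Gamma$.
\end{theo}

\section{Operations on ample groupoids}\label{sec:operations}

\subsection{Removing the stabilizers}

Twisting by an action of product type makes a graded groupoid principal. Related devices give principal models of Kirchberg algebras, see \cite{BCSS}.

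\begin{prop}\label{prop:twist}
Let $c$ be a grading of $G$. There are a Cantor set $Y$, a principal groupoid $G^c$ over $G^{(0)} \times Y$, and a morphism $G \to G^c$ inducing
\[
H_\bullet(G^c) \simeq H_\bullet(G) \otimes \Q, \qquad K_\bullet(G^c) \simeq K_\bullet(G) \otimes \Q.
\]
If $G$ is minimal, or amenable, then so is $G^c$.
\end{prop}

\begin{proof}
Put $Y = \prod_{n \ge 1} \Z/n$. The arrows of $G^c$ are the triples $(g, y', y)$, from $(s(g), y)$ to $(r(g), y')$, such that $y'_n = y_n + c(g)$ for all but finitely many $n$. Let $R_n$ be the pair groupoid of $\prod_{j \le n} \Z/j$. The triples for which the equation holds beyond $n$ form a proper extension of $G \times R_n$. We topologize $G^c$ as the increasing union of these groupoids.

An element of a stabilizer has $c(g) \equiv 0 \pmod n$ for all large $n$. So $c(g) = 0$, and the element is trivial. The claims on minimality and amenability follow from the description as a union.

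By (P1), each invariant of $G^c$ is the inductive limit of that of $G \times R_n$, which by (P2) is that of $G$. The $n$-th connecting map is pullback to the $n$-fold cover $G \ltimes (G^{(0)} \times \Z/n)$, followed by its inclusion into the product of $G$ with the pair groupoid of $\Z/n$. After projecting back to $G$, this is multiplication by $n$ on the bar complex. On C$^*$-algebras it sends a function $f$ supported on $c^{-1}(k)$ to $f \otimes u^k$, where $u \in M_n(\mathbb C)$ is the cyclic shift. Diagonalizing $u$ gives a direct sum of $n$ gauge automorphisms, each homotopic to the identity. So the map is multiplication by $n$ on $K$-theory as well.
\end{proof}

\subsection{Killing classes in degree zero}

Let $\cE$ be the graph with vertices $v_0, v_1, \dots$, $w$, $s_+$, $s_-$, with one loop at each $v_i$, two loops at $w$, and the further edges
\[
v_{i+1} \to v_i, \qquad v_0 \to w, \qquad v_0 \to s_+, \qquad w \to s_-.
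\]
The homomorphism in (P7) is $v_{i+1} \mapsto -v_i$, $v_0 \mapsto -w - s_+$, $w \mapsto -w - s_-$. Hence $H_0(G_\cE) \simeq \Z$, with generator $s_+ = s_-$. Let $P$ be the restriction of $G_\cE$ to the infinite paths. This is the groupoid of the graph with its two sinks removed, so
\begin{equation}\label{eq:P}
H_1(P) \simeq K_1(P) \simeq \Z, \qquad K_0(P) = 0, \qquad H_n(P) = 0 \quad (n \ne 1).
\end{equation}
The finite paths are isolated and dense in $\partial\cE$, and form two orbits. By (P3), the boundary map $H_1(P) \to \Z s_+ \oplus \Z s_-$ sends a generator to $s_+ - s_-$.

\begin{prop}\label{prop:attach}
Let $G$ be a principal groupoid over $X$, and let $(a_j)_{j \in J}$ be a countable family in $H_0(G)$. There is a graded groupoid $G^a$ whose unit space contains $X$ as an open set, with the following properties. Its restriction to $X$ is $G$. Its restriction to the complement of the saturation of $X$ is $\coprod_J P$. The boundary map $\bigoplus_J H_1(P) \to H_0(G)$ sends the $j$-th generator to $a_j$.
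\end{prop}

\begin{proof}
Write $a_j = [B_j^+] - [B_j^-]$, where each $B_j^\pm$ is a nonempty finite disjoint union of copies of compact open subsets of $X$. Form $Z_j$ from $\partial \cE$ by replacing every finite path ending at $s_\pm$ by an open copy of $B_j^\pm$. The remaining basic open sets are preimages of open sets of $\partial\cE$. Then $G_\cE \ltimes Z_j$ is a proper extension of $G_\cE$.

Let $G^a$ be the groupoid over $X \sqcup \coprod_j Z_j$ generated by $G$, by the actions of $G_\cE$, and by the local homeomorphisms $B_j^\pm \to X$ on the copies attached to paths of length zero. The saturation $U$ of $X$ consists of $X$ and all copies of the $B_j^\pm$. Over $U$, the groupoid is the pullback of $G$ along $U \to X$, so it is principal. At an infinite path all germs come from $G_\cE$. Thus the restriction to the complement of $U$ is $\coprod_J P$, and the change in path length is a grading. The boundary map is as stated, by naturality of (P3) for the morphisms $G_\cE \to G^a$.
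\end{proof}

\subsection{Passing to a minimal groupoid}

The next groupoid is a model for the Toeplitz--Pimsner algebras of \cite{Kum}.

\begin{prop}\label{prop:minimal}
For every nonempty principal groupoid $G$ there is a minimal graded groupoid $G'$ with $H_\bullet(G') \simeq H_\bullet(G)$ and $K_\bullet(G') \simeq K_\bullet(G)$.
\end{prop}

\begin{proof}
Choose a countable dense invariant set $O \subset X = G^{(0)}$, and let $G$ act on the first factor of $E = O \times \N$. Consider the set of words
\[
Z = E^\N \sqcup \coprod_{n \ge 0} E^n \times X,
\]
and let $\epsilon(z) \in X$ be the point underlying the first letter of $z$. For $w \in E^n$ and compact open $B \subset X$, put $Z(w; B) = \{wz \mid \epsilon(z) \in B\}$. The characteristic functions of these sets span an algebra, whose characters are the evaluations at points of $Z$. This makes $Z$ a locally compact, totally disconnected space, on which $\epsilon$ is proper. The groupoid $G$ acts on $Z$ through the first letter.

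Let $G'$ be generated by this action and the maps $z \mapsto ez$ for $e \in E$. Each germ is represented by a map $wz \mapsto w'\phi(z)$, with $\phi$ a bisection of $G$. The finite words are dense, so $c = |w'| - |w|$ depends only on the germ. If $c = 0$ and the map fixes $wz$, then $w = w'$ and $\phi$ fixes $\epsilon(z)$, so the germ is trivial. Thus $c$ is a grading, and $G \ltimes Z \subset \ker c$ defines a morphism $\iota$.

A basic open set is a nonempty $Z(w; B)$ with finitely many sets $Z(ww_i; B_i)$ removed, where the $w_i$ are nonempty words. It contains $weZ$ for some $e$, because infinitely many letters lie over $B$. Every orbit meets $weZ$, so $G'$ is minimal.

The algebra $A = C^*_r G$ acts faithfully on $\ell^2(O)$ and on $\ell^2(E)$. Hence the Toeplitz algebra of the correspondence $\ell^2(E) \otimes A$ acts faithfully on $\bigoplus_n \ell^2(E^n \times O)$. There it is generated by $A$, acting on the first letter, and by the operators $z \mapsto ez$ multiplied by elements of $A$. This is also the image of $C^*_r G'$, which acts faithfully because $\coprod_n E^n \times O$ is a dense invariant set with trivial stabilizers. The inclusion of $A$ in the Toeplitz algebra is a KK-equivalence \cite[Theorem 4.4]{Pim}, which gives the claim on $K$-theory.

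For homology, let $G_n$ be the restriction of $\ker c$ to the closed invariant set $Z_n = \coprod_{j \le n} E^j \times X$. The retractions $Z \to Z_n$, given by $wz \mapsto w\epsilon(z)$ for $|w| = n$, define morphisms $G_{n-1} \to G_n \to \ker c$. By (P1), $H_\bullet(\ker c) = \varinjlim H_\bullet(G_n)$. The morphism $G_{n-1} \to G_n$ splits the restriction to $Z_{n-1}$. Over the complement $E^n \times X$, the groupoid $G_n$ is the product of a pair groupoid with $G$. Now (P2) and (P3) give
\[
H_\bullet(\ker c) = \bigoplus_{n \ge 0} \beta^n \iota_* H_\bullet(G),
\]
where $\beta$ is induced by $z \mapsto ez$ for a fixed letter $e$, and each $\beta^n \iota_*$ is injective.

The skew product $G' \times_c \Z$ is the increasing union of its restrictions to the saturations of the sets $Z \times \{k\}$. Each restriction is equivalent to $\ker c$, and the inclusions induce $\beta$. Therefore $H_\bullet(G' \times_c \Z) \simeq H_\bullet(G) \otimes \Z[t, t^{-1}]$, with a generator of $\Z$ acting by $t$. We conclude by (P5).
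\end{proof}

\section{Independence of homology and \texorpdfstring{$K$}{K}-theory}\label{sec:HK}

\subsection{A tree of expanders}

Take $F$ and $F_n$ from Section \ref{sec:expanders}, and put $m = 27$ and $D_n = F/F_n$. The quotient maps make $D = \coprod_{n \ge 0} D_n$ a rooted tree, with root $o \in D_0$, in which every vertex has $m$ children. The group $F$ acts on this tree, and it acts freely on the space of ends $\bar F = \varprojlim D_n$. Write $\bar D = D \sqcup \bar F$ for the end compactification.

Consider trees in which every vertex has $m$ children and at most one parent. A \emph{numbering} of such a tree is a map from the non-root vertices to $\{1, \dots, m\}$ that is bijective on the children of each vertex. Let $\bar\Omega$ be the set of isomorphism classes of such trees, equipped with a marked vertex and a family $(\lambda_g)_{g \in F}$ of numberings. Two classes are close if they agree on a large ball around the mark, for $g$ in a large finite set. This makes $\bar\Omega$ a profinite space, on which $F$ acts by $(h\lambda)_g = \lambda_{gh}$. The trees without a root form a closed invariant set $\Omega$.

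Fix one numbering $\lambda$ of $D$, and identify $x \in D_n$ with the point
\[
\bigl([D, x, (\lambda \circ g)_{g \in F}],\; x,\; n\bigr) \in \bar\Omega \times \bar D \times \hat\Z.
\]
This identification is equivariant, where $F$ acts trivially on the profinite integers $\hat\Z$. Put
\[
\partial = \Omega \times \bar F \times \hat\Z, \qquad X = D \sqcup \partial.
\]
Then $X$ is compact and the points of $D$ are isolated. We do not need $D$ to be dense.

For $1 \le a \le m$, let $\sigma_a \colon X \to X$ move the mark to its child with $\lambda_1 = a$. On $\partial$, it keeps the coordinate in $\bar F$ and adds $1$ to the coordinate in $\hat\Z$. The $\sigma_a$ are homeomorphisms onto clopen sets that partition $X \setminus \{o\}$. Their common left inverse $\pi \colon X \setminus \{o\} \to X$ moves the mark to its parent, so it commutes with $F$. Let $T$ be the groupoid generated by $F$ and the $\sigma_a$. The set $D$ is a single open orbit.

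\begin{lemm}
The groupoid $T$ is principal, and $T|_\partial = F \ltimes G_\pi$, where $G_\pi$ is the Deaconu--Renault groupoid of $\pi|_\partial$.
\end{lemm}

\begin{proof}
For each composite $\phi$ of the generators and their inverses, there are $j, k \ge 0$ and $g \in F$ with $\pi^j \phi = g \pi^k$ outside a finite subset of $D$. The coordinates in $\hat\Z$ and $\bar F$ of a point of $\partial$ and of its image determine $j - k$ and $g$. If $\phi$ fixes such a point, then $j = k$ and $g = 1$. Since $\pi^k$ is locally injective, $\phi$ is then the identity nearby. The points of $D$ are isolated, so both claims follow.
\end{proof}

\begin{prop}\label{prop:rootK}
We have $[\{o\}] = 0$ in $K_0(T)$.
\end{prop}

\begin{proof}
The algebra $C^*_r T$ acts faithfully on the sum of the $\ell^2$-spaces of the orbits. Regard $\mu \in \Q F$ as an element of this algebra. On an orbit in $\partial$ the nonamenable group $F$ acts freely, so there $\mu$ has the norm it has in $C^*_r F$, which is less than $1$. Together with Selberg's theorem, this shows that $1$ is isolated in the spectrum of $\mu$. The spectral projection $p \in C^*_r T$ at $1$ vanishes on the orbits in $\partial$. Its range in $\ell^2(D)$ is spanned by the constant unit vectors $\xi_n \in \ell^2(D_n)$.

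The isometry $v = m^{-1/2} \sum_a \sigma_a \in C^*_r T$ satisfies $v\xi_n = \xi_{n+1}$. Hence $v p v^* = p - 1_{\{o\}}$, and $[p] = [p] - [\{o\}]$.
\end{proof}

\begin{prop}\label{prop:rootH}
We have $H_n(T) \otimes \Q = 0$ for $n > 0$, and $[\{o\}] \ne 0$ in $H_0(T) \otimes \Q$.
\end{prop}

\begin{proof}
The homology of $T|_D$ is $\Z[\{o\}]$, in degree $0$. By (P3), it is enough to show that $T|_\partial$ has no rational homology in positive degrees. Let $M$ and $M_0$ be the spaces of locally constant $\Q$-valued functions on $\partial$ and on $\bar F \times \hat\Z$. By (P5) and (P6), it suffices to prove that $1 - \pi_*$ is injective on $M$, and that its cokernel $N$ satisfies $H_n(F, N) = 0$ for $n > 0$.

Fix a tree $\cT$ without a root, and a vertex $v_0$. Give $v_0$ height $0$, and let the height increase by $1$ from child to parent. Let $L_v$ be the finite set of numberings of the children of $v$. Then
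\[
\Omega = \cL/U, \qquad \cL = \prod_{(g, v) \in F \times \cT} L_v,
\]
where $U$ is the compact group of height-preserving automorphisms of $\cT$ fixing $v_0$. The space of locally constant functions on $\cL$ is $\bigoplus_J W_J$. Here $J$ runs over the finite subsets of $F \times \cT$, and $W_J$ is the tensor product, over $(g, v) \in J$, of the spaces of mean zero functions on $L_v$.

For $j \in \Z$, let $W^j$ be the sum of the $W_J$ over the nonempty $J$ whose highest vertex has height $j$. It is invariant under the commuting actions of $F$ and $U$. So we have a decomposition of $F$-modules
\[
M = M_0 \oplus M', \qquad M' = \bigoplus_{j \in \Z} M^j, \qquad M^j = (W^j)^U \otimes M_0.
\]
Being torsion-free, $F$ permutes the nonempty sets $J$ freely. Thus $W^j$ and $W^j \otimes M_0$ are free $\Q F$-modules. Averaging over $U$ shows that $M^j$ is a direct summand of the latter, so $M'$ is projective.

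On $M_0$, the operator $\pi_*$ is $m$ times a translation of $\hat\Z$. This translation has finite order on each function, so $1 - \pi_*$ is bijective on $M_0$. On $M'$, the operator $\pi_*$ sums over the positions of the mark at the children of $v_0$, which have height $-1$. So it maps $M^j$ into $M^{j-1}$. By looking at the highest nonzero component, we see that $1 - \pi_*$ is injective both on $M'$ and on $H_0(F, M') = \bigoplus_j H_0(F, M^j)$. Therefore
\[
0 \to M' \xrightarrow{1 - \pi_*} M' \to N \to 0
\]
is a projective resolution, and it shows that $H_n(F, N) = 0$ for $n > 0$.
\end{proof}

\subsection{Prescribing the invariants}

We first isolate the two smallest possible discrepancies.

\begin{prop}\label{prop:blocks}
There are principal groupoids $G_H$ and $G_K$ with the following properties.
\begin{enumerate}
\item The homology of $G_H$ is $\Q$, concentrated in degree $0$, and $K_\bullet(G_H \times G) = 0$ for every groupoid $G$.
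\item We have $H_\bullet(G_K) = 0$, $K_0(G_K) = 0$, and $K_1(G_K) \simeq \Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $a_j \in H_0(T)$ whose images form a basis of a complement of $\Q[\{o\}]$ in $H_0(T) \otimes \Q$. Put $R = (T^a)^c$ and $B = \{o\} \times Y$. By Propositions \ref{prop:twist}, \ref{prop:attach} and \ref{prop:rootH}, together with \eqref{eq:P} and (P3), the homology of the principal groupoid $R$ is $\Q[B]$, in degree $0$. By Proposition \ref{prop:rootK} and (P1), we have $[B] = 0$ in $K_0(R)$.

Regard $B$ as a groupoid consisting of units, and form the restricted product
\[
G_H = \bigcup_{n \ge 1} R^n \times B \times B \times \cdots.
\]
It is principal. By (P1), each invariant of $G_H \times G$ is the inductive limit of that of $R^n \times G$, along external multiplication by $[B]$. In $K$-theory these maps are zero. In homology they are isomorphisms, by (P4). This proves (1).

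Now apply Proposition \ref{prop:attach} to $G_H$ and one nonzero element $a \in H_0(G_H)$. By (P3), the groupoid $(G_H)^a$ has no rational homology. Since $P$ is amenable and $K_\bullet(G_H) = 0$, it has the $K$-theory of $P$. So $G_K = ((G_H)^a)^c$ satisfies (2).
\end{proof}

\begin{theo}\label{thm:independence}
Let $A_n$ ($n \ge 0$) and $B_0, B_1$ be countable $\Q$-vector spaces. There is a minimal principal groupoid $G$ over the Cantor set with $H_n(G) \simeq A_n$ and $K_i(C^*_r G) \simeq B_i$.
\end{theo}

\begin{proof}
The groupoid $P^c$ is principal and amenable, and its only nonzero invariants are $H_1 \simeq K_1 \simeq \Q$. By (P4) and Proposition \ref{prop:blocks}, each of the principal groupoids
\[
G_H \times (P^c)^n, \qquad G_K \times P^c, \qquad G_K
\]
has exactly one nonzero invariant, namely $H_n \simeq \Q$, $K_0 \simeq \Q$, and $K_1 \simeq \Q$ respectively. Take the disjoint union of $\dim A_n$ copies of the first for each $n$, $\dim B_0$ copies of the second, and $\dim B_1$ copies of the third. To make sure that the union is nonempty, add $G_H \times G_K$, whose invariants all vanish.

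The result is principal and has the required invariants. Apply Proposition \ref{prop:minimal}, and then Proposition \ref{prop:twist}, to get a minimal principal groupoid with the same invariants. Finally restrict to $C \times Y$, where $C$ is any nonempty compact open set. This is a Cantor set, and (P2) applies.
\end{proof}

\begin{rema}
Propositions \ref{prop:twist} and \ref{prop:rootH} both lose torsion information. We do not know whether arbitrary countable abelian groups can be prescribed in Theorem \ref{thm:independence}.
\end{rema}

\section{Group \texorpdfstring{C$^*$}{C*}-algebras}\label{sec:groups}

\subsection{The acting group}

We now use the graphs $\Theta_k$ of Section \ref{sec:expanders}. Let $S$ be a finite alphabet with a fixed point free involution $s \mapsto s^{-1}$. A \emph{labelling} of a graph assigns letters to its oriented edges, so that opposite orientations get inverse letters and the edges leaving a vertex get distinct letters.

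Given labellings of the $\Theta_k$ and a set $I$ of indices, let $\Lambda$ be the group generated by $S$ whose relators are the labels of the closed paths in $\Theta_k$, for $k \in I$. Its Cayley graph $\Cay(\Lambda)$ has an edge labelled $s$ from $g$ to $gs$, and $|g|$ denotes the word length. A \emph{plate of type $k$}, for $k \in I$, is a label-preserving map $\Theta_k \to \Cay(\Lambda)$. Exactly one such map sends a given vertex of $\Theta_k$ to a given element of $\Lambda$.

The next proposition, proved in Appendix \ref{sec:app}, decomposes $\Cay(\Lambda)$ into a tree and disjoint blocks, each block being almost all of a plate.

\begin{prop}\label{prop:plates}
There are arbitrarily large alphabets $S$, with labellings of the $\Theta_k$ computable from $k$, such that the following hold for every $I$.
\begin{enumerate}
\item Plates are injective, and distinct plates have distinct images. We identify them with these subgraphs.
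\item Each plate $H$ of type $k$ has a number $\rho_H$ such that the complement in $H$ of
\[
H^\circ = \{g \in H \mid |g| \ge \rho_H\}
\]
lies in a ball of $H$ of radius $3\ell_k$.
\item If $H \ne H'$, then $H^\circ \cap H'^\circ = \emptyset$. If moreover $1 \in H'$, then $H^\circ \cap H' = \emptyset$.
\item There is a spanning tree of $\Cay(\Lambda)$ such that every edge outside it is an edge of some plate $H$, with both ends in $H^\circ$.
\end{enumerate}
\end{prop}

\subsection{A linear subshift}

Identify $\Sigma = \bF_2^S$ with the set of subsets of $S$, and call an element \emph{active} if it has cardinality $d$. Fix $S$ as in Proposition \ref{prop:plates}, so large that the proportion of active elements is at most $2^{-12}$. Let $\chi_k \in \Sigma^{V_k}$ assign to each vertex the set of labels leaving it. All coordinates of $\chi_k$ are active.

\begin{lemm}\label{lem:code}
For all $k$ beyond some $k_0$ there is a $k$-dimensional subspace $C_k \subset \Sigma^{V_k}$ containing $\chi_k$, such that:
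\begin{enumerate}
\item every element of $C_k$ other than $\chi_k$ has at most $|V_k|/4$ active coordinates;
\item the restriction map $C_k \to \Sigma^B$ is surjective for every ball $B$ of radius $3\ell_k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $n = |V_k| \ge k$, and take the span of $\chi_k$ and independent uniformly random vectors $y_1, \dots, y_{k-1}$. A linear combination involving some $y_i$ is uniformly distributed. It has more than $n/4$ active coordinates with probability at most $2^n \cdot 2^{-12n/4} = 2^{-2n}$, and it vanishes with probability at most $2^{-2n}$. There are fewer than $2^k$ such combinations. So the dimension is $k$ and (1) holds, except with probability at most $2^{1-k}$.

A nonzero functional on $\Sigma^B$ kills all the $y_i$ with probability $2^{1-k}$. There are at most $2k$ balls, each with at most $2k^{1/8}$ vertices. So (2) fails with probability at most $2k \cdot 2^{2|S|k^{1/8}} \cdot 2^{1-k}$. Both bounds tend to $0$.
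\end{proof}

Let $C_k$ be the first such subspace in a fixed enumeration, so that it is computable from $k$. For a set $I$ of integers beyond $k_0$, with its group $\Lambda$, put
\[
\Xi = \{x \in \Sigma^\Lambda \mid x|_H \in C_k \text{ for every } k \in I \text{ and every plate } H \text{ of type } k\}.
\]
This is a profinite abelian group, on which $\Lambda$ acts by the automorphisms $(gx)(h) = x(g^{-1}h)$. Call a plate $H$ of type $k$ \emph{lit} in $x$ if $x|_H = \chi_k$.

\begin{lemm}\label{lem:prob}
For the Haar probability measure on $\Xi$, a plate of type $k$ is lit with probability $2^{-k}$.
\end{lemm}

\begin{proof}
By translation we may assume that the plate $H_0$ contains $1$. It is enough to show that the restriction homomorphism $\Xi \to C_k$ is surjective. By compactness, we only have to extend a given codeword on $H_0$ to codewords on finitely many other plates $H_1, \dots, H_n$.

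Order these so that $\rho_{H_1} \le \dots \le \rho_{H_n}$. We claim that $H_i \cap H_j^\circ = \emptyset$ for $i < j$. For $i = 0$ this is Proposition \ref{prop:plates}(3). For $i \ge 1$, a common vertex $g$ would have $|g| \ge \rho_{H_j} \ge \rho_{H_i}$, so it would lie in $H_i^\circ \cap H_j^\circ = \emptyset$. Thus, when we come to $H_j$, the values already chosen on it lie in a ball of the radius allowed in Lemma \ref{lem:code}(2), and they extend to a codeword.
\end{proof}

\subsection{A projection with prescribed trace}

Define $\Gamma_I = \widehat\Xi \rtimes \Lambda$, where $\widehat\Xi$ is the Pontryagin dual. The group $\widehat\Xi$ is the quotient of $\bigoplus_\Lambda \widehat\Sigma$ by the annihilators of the $C_k$, placed on all plates. So $\Gamma_I$ is generated by $S$ and one copy of $\widehat\Sigma$, and it is recursively presented if $I$ is recursive.

The Fourier transform identifies $C^*_r \Gamma_I$ with the C$^*$-algebra of the ample groupoid $\Lambda \ltimes \Xi$. This algebra has the faithful family of representations $(\pi_x)_{x \in \Xi}$ on $\ell^2(\Lambda)$ given by
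\[
\pi_x(f)\delta_g = f(g^{-1}x)\delta_g, \qquad \pi_x(u_h)\delta_g = \delta_{gh^{-1}} \qquad (f \in C(\Xi),\ h \in \Lambda),
\]
and its canonical trace is $\tau(b) = \int_\Xi \langle \pi_x(b)\delta_1, \delta_1 \rangle \, dx$. Let $e_s \in C(\Xi)$ be the indicator of the condition that $x(1)$ is active and contains $s$, and put
\[
a = \sum_{s \in S} e_s u_s e_{s^{-1}}.
\]
Then $a$ is self-adjoint, and $\pi_x(a)$ is the adjacency operator of a subgraph $\cG_x$ of $\Cay(\Lambda)$. The edge from $g$ to $gs$ belongs to $\cG_x$ when $x(g)$ and $x(gs)$ are both active, $s \in x(g)$, and $s^{-1} \in x(gs)$. All degrees in $\cG_x$ are at most $d$.

\begin{prop}\label{prop:gap}
The spectrum of $a$ lies in $[-d/2, d/2] \cup \{d\}$. The spectral projection $p \in C^*_r \Gamma_I$ at $d$ has trace $\sum_{k \in I} 2^{-k}$.
\end{prop}

\begin{proof}
Fix $x \in \Xi$. A lit plate is a $d$-regular subgraph of $\cG_x$, hence a connected component. On it, $\pi_x(a)$ has the eigenvalue $d$ on the constants, and norm at most $2\sqrt d$ on their complement.

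Consider the rest of $\cG_x$. Its edges in the spanning tree of Proposition \ref{prop:plates}(4) form a forest of degree at most $d$. The adjacency operator of this forest is $b + b^*$, where $b$ sends a vertex to its parent, and $\|b\| \le \sqrt d$.

Each remaining edge is an edge of a plate $H$ that is not lit, and joins two active vertices of $H^\circ$. The sets $H^\circ$ are disjoint, so these edges give a block diagonal operator. By Lemma \ref{lem:code}(1), the set $W$ of active vertices of such a plate has $|W| \le |H|/4$. The block is dominated entrywise by the compression of the adjacency operator of $H$ to $\ell^2(W)$. Splitting off the constants, we see that this compression has norm at most $d|W|/|H| + 2\sqrt d$. So, off the lit plates,
\[
\|\pi_x(a)\| \le d/4 + 4\sqrt d < d/2.
\]
This bound is independent of $x$, which proves the first claim.

It follows that $p \in C^*_r \Gamma_I$, and that $\pi_x(p)$ is the sum of the projections onto the constants of the lit plates. Exactly $|V_k|$ plates of type $k$ contain $1$. By Lemma \ref{lem:prob},
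\[
\tau(p) = \sum_{H \ni 1} \frac{\operatorname{Prob}(H \text{ is lit})}{|H|} = \sum_{k \in I} 2^{-k}. \qedhere
\]
\end{proof}

\begin{theo}\label{thm:trace}
For every real $t > 0$ there are a finitely generated group $\Gamma$ and a projection of trace $t$ in a matrix algebra over $C^*_r \Gamma$. If $t$ is computable, then $\Gamma$ can be chosen recursively presented.
\end{theo}

\begin{proof}
Using the nonterminating binary expansion, write $t = t_0 + \sum_{k \in I} 2^{-k}$, where $t_0 \ge 0$ is a dyadic rational and $I$ is an infinite set of integers beyond $k_0$. If $t$ is computable, then $I$ is recursive. Take $\Gamma = \Gamma_I$. By Lemma \ref{lem:prob}, $C(\Xi)$ contains projections of trace $2^{-k}$ for arbitrarily large $k$, and a direct sum of copies of one of them has trace $t_0$. Add the projection of Proposition \ref{prop:gap}.
\end{proof}

\begin{coro}\label{cor:fp}
There is a finitely presented group $\Pi$ with the following property. For every countable group $\Gamma \supset \Pi$, the group $\tau(K_0(C^*_r \Gamma))$ contains all computable real numbers, and the assembly map of $\Gamma$ has a cokernel of infinite rank.
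\end{coro}

\begin{proof}
By Higman's theorem \cite{Hig}, some finitely presented group $\Pi$ contains every finitely generated, recursively presented group. An inclusion of groups induces a trace-preserving inclusion of reduced C$^*$-algebras, so Theorem \ref{thm:trace} gives the first claim. By Theorem \ref{thm:luck}, the trace induces a homomorphism from the cokernel to $\mathbb R/\Q$. Its image has infinite rank.
\end{proof}

\begin{rema}
Satisfying the Baum--Connes conjecture is thus a Markov property of finitely presented groups. By the Adian--Rabin theorem \cite[Section IV.4]{LS}, no algorithm decides it from a presentation.
\end{rema}

\begin{rema}
The groups $\Gamma_I$ have $2$-torsion, so the construction says nothing about the Kadison--Kaplansky conjecture.
\end{rema}

\appendix
\section{Geometry of the plates}\label{sec:app}

Here we prove Proposition \ref{prop:plates}. Paths are oriented and have no backtracking.

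\subsection{Labellings}

Small cancellation labellings of expanders are due to Osajda \cite{Osa}. We need a computable version for our dense sequence of graphs. Like his, our proof uses the Lov\'asz local lemma.

\begin{lemm}\label{lem:colour}
For every large $q$ there are colorings $V_k \to \{1, \dots, q\}$, computable from $k$, such that:
\begin{enumerate}
\item distinct vertices at distance at most $2$ have distinct colors;
\item the color sequence of a path of length $\ell_j$ in $\Theta_j$ occurs on no other path in $\coprod_k \Theta_k$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use the following form of the local lemma. Suppose that finitely many events $B$ depend on sets $V(B)$ of independent variables, and that for each variable $v$
\begin{equation}\label{eq:LLL}
\sum_{B \colon v \in V(B)} 2^{|V(B)|} \operatorname{Prob}(B) \le \frac12.
\end{equation}
Then all the events can be avoided. This is \cite[Lemma 5.1.1]{AS} with the weights $2^{|V(B)|} \operatorname{Prob}(B)$.

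Suppose that the graphs before $\Theta_k$ are colored, and color $V_k$ uniformly at random. The events of the first kind are the violations of (1). An event of the second kind says that two paths $\alpha \subset \Theta_k$ and $\alpha' \subset \Theta_j$ of length $\ell = \ell_j$, with $j \le k$, have the same color sequence. We include it only if the $i$-th vertices satisfy $\alpha_i \ne \alpha'_i$ for every $i$. Avoiding these events is enough. Indeed, under (1), two paths with the same colors and the same $i$-th vertex coincide, and the sequence $(\ell_j)$ is nondecreasing.

An event of the second kind depends on at most $2\ell + 2$ vertices. If $j < k$, its probability is $q^{-\ell-1}$. If $j = k$, the pairs $\{\alpha_i, \alpha'_i\}$ form a graph with at least $\ell + 1$ vertices, none of them isolated, so the probability is at most $q^{-\ell/2}$. At most $(\ell+1)d^\ell$ paths of length $\ell$ pass through a given vertex, and the graphs with $\ell_j = \ell$ have at most $2 \cdot 257^{48(\ell+1)}$ vertices in total. So a vertex is involved in at most $C^\ell$ events of length $\ell$, for an absolute constant $C$. The sum in \eqref{eq:LLL} is therefore at most
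\[
4d^2/q + \sum_{\ell \ge 1} 4^{\ell+1} C^\ell q^{-\ell/2}.
\]
This is at most $1/2$ for large $q$, independently of $k$ and of the earlier colorings. At each step we take the first valid coloring.
\end{proof}

Put $S = \{s_{ij} \mid 1 \le i \ne j \le q\}$ with $s_{ij}^{-1} = s_{ji}$, and label an edge from color $i$ to color $j$ by $s_{ij}$. A \emph{piece} is a path whose label also occurs on another path. By Lemma \ref{lem:colour}, a piece in $\Theta_k$ has length less than $\ell_k \le \operatorname{girth}(\Theta_k)/16$. This is the graphical $C'(1/16)$ condition, and we quote two of its standard consequences.

\begin{itemize}
\item[(S1)] Every plate is an isometric embedding with convex image \cite[Lemma 2.15]{GS}.
\item[(S2)] A simple closed path in $\Cay(\Lambda)$ either lies in a plate or contains two edge-disjoint \emph{shells}. A shell is a subpath that lies in a plate, and is completed to a simple cycle of that plate by at most three pieces.
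\end{itemize}

For (S2), one takes a van Kampen diagram whose interior arcs are pieces \cite[Lemma 2.13]{Gru}, and applies Greendlinger's lemma \cite[Theorem V.4.3]{LS}.

Write $\ell_H = \ell_k$ for a plate $H$ of type $k$. A path common to two distinct plates is a piece in both, so
\begin{equation}\label{eq:piece}
\text{a path in $H \cap H'$, with $H \ne H'$, has length less than $\min(\ell_H, \ell_{H'})$.}
\end{equation}
Together with (S1), this gives Proposition \ref{prop:plates}(1). A shell in $H$ has length greater than $13\ell_H$, and its ends are at distance less than $3\ell_H$. In particular it is not a geodesic.

\subsection{Geodesics}

We regard $\Cay(\Lambda)$ as a metric graph.

\begin{lemm}\label{lem:tip}
Let $v$ be a vertex or the midpoint of an edge. Suppose that two geodesics from $1$ arrive at $v$ from different directions. Then some plate $H$ contains final segments of both, each of length greater than $5\ell_H$.
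\end{lemm}

\begin{proof}
Let $u$ be the last common point before $v$. Between $u$ and $v$ the geodesics form a simple closed path. If it lies in a plate $H$, then each side has length at least $8\ell_H$. Otherwise it contains two edge-disjoint shells, and each has $u$ or $v$ in its interior. So one shell, lying in a plate $H$, has $v$ but not $u$ in its interior. It consists of final segments of lengths $l$ and $l'$, with $l + l' > 13\ell_H$ and $|l - l'| < 3\ell_H$.
\end{proof}

Call $e \in H$ an \emph{entry point} if some geodesic from $1$ to $e$ meets $H$ only in $e$.

\begin{lemm}\label{lem:entry}
Any two entry points of a plate $H$ are at distance less than $\ell_H$.
\end{lemm}

\begin{proof}
Let $e \ne e'$ be entry points, with geodesics $\alpha$ and $\alpha'$, and let $u \notin H$ be the last common vertex of these geodesics. Join $e$ to $e'$ by a geodesic $\gamma$ in $H$. This gives a simple triangle with corners $u$, $e$, $e'$. By \eqref{eq:piece}, it suffices to show that $\gamma$ lies in a second plate. If the whole triangle lies in a plate, we are done, since $u \notin H$.

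Otherwise there is a shell $\sigma$, in a plate $H'$, that does not have $u$ in its interior. It is not a geodesic, so it has another corner, say $e$, in its interior. Hence it contains an edge of $\alpha$, and $H' \ne H$. Suppose that $\sigma$ does not contain $\gamma$. Then it consists of a part of $\gamma$, shorter than $\ell_{H'}$, and a part of $\alpha$. The latter is a geodesic of length greater than $12\ell_{H'}$ whose ends are at distance less than $4\ell_{H'}$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plates}]
It remains to prove (2)--(4). Let $e_0$ be a vertex of $H$ nearest to $1$, which is an entry point, and put $\rho_H = |e_0| + 2\ell_H$. A geodesic from $1$ to $g \in H$ first meets $H$ at an entry point $e$, and then stays in $H$ by convexity. By Lemma \ref{lem:entry}, we have $\dist(e_0, e) < \ell_H$, and so $|e_0| \le |e| < |e_0| + \ell_H$.

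If $g \notin H^\circ$, then $\dist(e, g) < 2\ell_H$, and hence $\dist(e_0, g) < 3\ell_H$. This proves (2).

If $g \in H^\circ$, then the last $\ell_H$ edges of every geodesic from $1$ to $g$ lie in $H$. By \eqref{eq:piece}, this holds for at most one plate. If $1, g \in H'$, then such a geodesic lies in $H'$, and \eqref{eq:piece} again forces $H' = H$. This proves (3).

For (4), take a spanning tree of geodesics from $1$. Let $f$ be an edge outside it, and let $v$ be the point of $f$ farthest from $1$. This is an end or the midpoint of $f$. Two geodesics arrive at $v$ from different directions, at least one of them along $f$. Lemma \ref{lem:tip} gives a plate $H$ containing $f$, with $|v| > |e_0| + 5\ell_H$. Both ends of $f$ have length at least $|v| - 1 \ge \rho_H$.
\end{proof}

\end{document}
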